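# Normal surfaces and integral finiteness of skein modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kauffman bracket skein module of every compact oriented 3-manifold is finitely generated over the skein algebra of its boundary, once the cyclotomic polynomials are inverted in $\mathbb Z[A^{\pm1}]$. This is a sharp integral form of Witten's finiteness conjecture. It also proves, for $\mathrm{SL}_2$, the finite generation at non-roots of unity conjectured by Jordan and Romaidis. The same method gives the strong finiteness conjecture for toroidal boundary. It also shows that every knot has a colored Jones tail with quasi-polynomial coefficients, and that every Jones slope is the slope of a normal surface.

## 1. Introduction

Put
$$R=\mathbb Z[A^{\pm1}]\big[(1-A^j)^{-1}:j\ge1\big].$$
For a compact oriented 3-manifold $M$, let $\mathcal S(M)$ be the Kauffman bracket skein module over $R$. It is spanned by framed links, modulo $L_\times=AL_0+A^{-1}L_\infty$ and $L\sqcup\bigcirc=-(A^2+A^{-2})L$. It is a module over the skein algebra $\mathcal S(\partial M)$. The skein module over any field in which $A$ is not a root of unity is obtained from $\mathcal S(M)$ by base change.

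### Previous results

Witten conjectured that the skein module of a closed manifold is finite-dimensional over $\mathbb Q(A)$. This is known by work of Gunningham–Jordan–Safronov [GJS], Belletti–Detcherry [BD1] and Jordan–Romaidis [JR].

The strongest result for closed manifolds is due to Belletti [Be]: the dimension is finite, and uniformly bounded, at all complex parameters that are not roots of unity. Such a bound does not imply finite generation over $R$, as the $R$-module $\mathbb Q(A)$ shows. It also leaves open Jordan's expectation, recorded in [Be], that the dimension does not depend on the parameter.

For manifolds with boundary, Jordan and Romaidis proved finite generation over the boundary algebra at generic parameter. They conjectured it at every non-root of unity [JR, Conjecture 1]. Finite-dimensionality is also known after inverting *all* nonzero polynomials in the curves of a pants decomposition of $\partial M$ [BD1, Be].

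### New results

**Theorem A.** *For every compact oriented 3-manifold $M$, the module $\mathcal S(M)$ is finitely generated over $\mathcal S(\partial M)$. If $M$ is closed, it is a finitely generated $R$-module.*

Every cyclotomic polynomial must be inverted. Indeed, the integral skein module of $S^1\times S^2$ is $\mathbb Z[A^{\pm1}]\oplus\bigoplus_{k\ge1}\mathbb Z[A^{\pm1}]/(1-A^{2k+4})$ [HP], which is infinite-dimensional at every root of unity.

**Corollary.**

1. *Finite generation over the boundary algebra holds over every field, at every parameter that is not a root of unity.*
2. *For closed $M$ there is a nonzero $\varphi\in\mathbb Z[A]$ that annihilates the torsion of $\mathcal S(M)$ and makes $\mathcal S(M)[\varphi^{-1}]$ free. So the dimension equals the generic dimension at all but finitely many complex non-roots of unity.*

Part 1 follows by base change, and part 2 by generic freeness over the Noetherian domain $R$.

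Let $\Gamma$ be a finite set of disjoint simple closed curves in $\partial M$. Let $\mathcal O_\Gamma$ be obtained from $R[X_\gamma^{\pm1}:\gamma\in\Gamma]$ by inverting the binomials $1\pm A^jX^a$ with $j\ne0$ and $a\in\mathbb Z^\Gamma$. It is an algebra over the polynomial ring $R[\Gamma]$ via $\gamma\mapsto X_\gamma+X_\gamma^{-1}$.

**Theorem B.** *The module $\mathcal O_\Gamma\otimes_{R[\Gamma]}\mathcal S(M)$ is finitely generated under the commuting actions of $\mathcal O_\Gamma$ and $\mathcal S(\partial M\setminus\Gamma)$.*

Theorem A is the case $\Gamma=\emptyset$. For a pants decomposition, Theorem B says that only binomials need to be inverted in the theorem of [BD1].

Triangulations in the next two theorems need not be simplicial.

**Theorem C.** *Let $\partial M$ be a union of tori, and let $T$ be a triangulation of $M$ with one vertex on each torus. Let $\Gamma$ consist of one essential curve on each torus. If no normal surface in $T$ has nonempty boundary consisting of copies of curves of $\Gamma$, then $\mathcal S(M)$ is finitely generated over $R[\Gamma]$. Moreover, this conclusion always holds for some $\Gamma$.*

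For toroidal boundary, this proves the strong finiteness conjecture ([De]; [BD2, Conjecture 1.2]), over $R$ rather than $\mathbb Q(A)$. Previously recorded cases include torus knots, two-bridge links and some Seifert manifolds; see [BD1, BD2].

Now let $J(n)\in\mathbb Z[A^{\pm1}]$ be the colored Jones polynomial of a zero-framed knot in $S^3$, and let $\nu(n)$ be its lowest exponent. By [GL1, G2], there is a modulus such that on each residue class $\nu(n)$ is eventually a polynomial $-\frac ab n^2+O(n)$. The numbers $a/b$, together with their analogues for the highest exponent, are the *Jones slopes*.

The Slope Conjecture [G1] says that these are boundary slopes of essential surfaces. It is known for special classes, such as adequate knots [FKP].

Tails are known to exist for adequate knots [Ar], and full expansions for alternating knots [GL2]. For a general knot, the $i$-th lowest coefficient of $J(n)$ is eventually linearly recurrent [G2], and it can be unbounded [LV]. Garoufalidis and Vuong [GV] conjectured that a tail with quasi-polynomial coefficients always exists, as the first term of an expansion in powers of $A^{4n}$.

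We write $O(A^{km})$ for a sequence of series whose $A$-adic order is at least $km-\mathrm{const}$.

**Theorem D.** *For every knot in $S^3$:*

1. *In every triangulation of the exterior with one boundary vertex, each Jones slope is the boundary slope of a normal surface.*
2. *There is $r\ge1$ such that for each progression $n=n_0+rm$ there are $\Phi_j\in\mathbb Q(\!(A)\!)[m]$, with $\Phi_0\ne0$, satisfying*
$$A^{-\nu(n)}J(n)=\sum_{0\le j<k}\Phi_j(m)A^{jm}+O(A^{km})\qquad\text{for every }k.$$

A triangulation as in part 1 has only finitely many normal boundary slopes [JS]. Part 2 proves the existence of the tail conjectured in [GV], for $\mathfrak{sl}_2$ and all knots.

**What is not proved.** We do not prove the holonomicity half of [JR, Conjecture 1], nor exclude the finitely many exceptional parameters in the Corollary. The surfaces in Theorem D(1) are not shown to be essential, so we do not obtain the Slope Conjecture. The higher terms in Theorem D(2) may involve fractional powers of $A^{4n}$, which [GV] does not allow.

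### Method

Our method resembles that of Allegretti, Kim and Shan [AKS], and (3.3) is a version of their twisting lemma. They filter a skein algebra by vectors of intersection numbers. In the associated graded algebra, twisting becomes multiplication by a monomial $X$, a curve acts as $X+X^{-1}$, and products are governed by binomials. Generation statements, including integral ones, are then lifted from the graded algebra.

We filter the skein module of a 3-manifold by intersection numbers with the faces of a simple polyhedron. A vector of intersection numbers can be lowered by a local move unless it points towards a normal surface. Along a normal surface, a suitable composite of twisting moves gives a binomial relation (Proposition 3.1). This is the main new step, and it extends the relation for spheres in [HP]. We combine the relations by a compactness argument of Bieri and Strebel [BS].

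## 2. The filtration

Changing a framing multiplies a link by a *signed power* $\pm A^j$.

A *simple polyhedron* $\Pi\subset M$ is a compact, properly embedded 2-complex locally modelled on the dual 2-skeleton of a triangulation. It has faces, triple edges and vertices. Near a vertex there are four local regions $1,2,3,4$ and six local faces, where the face $ij$ separates region $i$ from region $j$.

Let $E$ be the set of faces, which we identify with the standard basis of $\mathbb Z^E$. For $n\in\mathbb Z^E$, let $F_n\subset\mathcal S(M)$ be spanned by the links in general position that meet each face $e$ in at most $n_e$ points. Then $\mathcal S(M)=\sum_nF_n$, and $F_n=0$ if some $n_e<0$.

We use two polyhedra. The first is the dual 2-skeleton $\Pi_T$ of a triangulation $T$.

For the second, write $M=M'\cup(\partial M\times[0,1])$, where $\partial M'=\partial M\times\{1\}$. Choose a simplicial triangulation of $M'$ whose dual graph in $\partial M'$ meets every component of $\Gamma\times\{1\}$, transversely. Let $\Pi_\Gamma$ be the union of its dual 2-skeleton, the surface $\partial M'$, and the annuli $\Gamma\times[0,1]$. Then:

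- All triple edges and vertices of $\Pi_\Gamma$ lie in the interior of $M$, and the three faces at each triple edge are distinct.
- The faces are discs, except for one annulus for each $\gamma\in\Gamma$.
- Cutting $M$ along $\Pi_\Gamma$ gives balls and thickenings of the components of $\partial M$ cut along $\Gamma$.

For $\Pi_\Gamma$, each $F_n$ is stable under $\mathcal S(\partial M\setminus\Gamma)$, and hence under $R[\Gamma]$.

### Normal weights

A *weight* is a nonzero vector $w\in\mathbb R_{\ge0}^E$. It is *normal* if:

- the triangle inequalities hold at each triple edge;
- at each vertex, the largest of $w_{12}+w_{34}$, $w_{13}+w_{24}$, $w_{14}+w_{23}$ occurs at least twice.

Let $w$ be normal. At a triple edge, give the corner of region $i$ between the faces $ij$ and $ik$ the weight
$$\alpha_i^{jk}=\tfrac12(w_{ij}+w_{ik}-w_{jk})\ge0,\qquad\text{so that}\qquad \alpha_i^{jk}+\alpha_j^{ik}=w_{ij}.\tag{2.1}$$
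At a vertex, number the regions so that
$$w_{13}+w_{24}=w_{14}+w_{23}=w_{12}+w_{34}+2q,\qquad q\ge0.\tag{2.2}$$
Substitution shows that the three corner weights in region $i$ have the form $\tau_i,\tau_i,\tau_i+q$. In regions $1,2,3,4$ respectively, the corner of weight $\tau_i+q$ lies between the faces
$$13\,|\,14,\qquad 24\,|\,23,\qquad 13\,|\,23,\qquad 24\,|\,14.\tag{2.3}$$
For $\Pi_T$, if all the $\tau_i$ and $q$ are integers, they count the triangles and quadrilaterals of a normal surface with edge weights $w$.

### Reducible weights

Call a weight $w$ *reducible* if there are an integer $N$ and a finite set $\Delta\subset\mathbb Z^E$, with $w\cdot\delta<0$ for all $\delta\in\Delta$, such that
$$F_n\subset\sum_{\delta\in\Delta}F_{n+\delta}\qquad\text{whenever }n_e\ge N\text{ for all }e\in\operatorname{supp}w.$$
For $\Pi_\Gamma$, call $w$ *reducible over $\mathcal O_\Gamma$* if this holds for the $\mathcal O_\Gamma$-spans in $\mathcal O_\Gamma\otimes\mathcal S(M)$.

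**Lemma 2.1.** *A weight that is not normal is reducible.*

*Proof.* Take $N=2$. A generating link of $F_n$ with fewer than $n_e$ points on some $e\in\operatorname{supp}w$ lies in $F_{n-e}$. So consider a link with exactly $n_e$ points on each such face.

Suppose $w_e>w_{e'}+w_{e''}$ at a triple edge. Push one intersection point on $e$ across that edge. This puts the link in $F_{n-e+e'+e''}$.

Otherwise all triangle inequalities hold, and at some vertex one of the three sums, say $w_{13}+w_{24}$, is strictly largest. Both of its terms are positive. For instance, $w_{24}=0$ would give $w_{13}\le w_{12}+w_{23}\le w_{12}+w_{34}$.

Slide one point on face $13$ and one on face $24$ close to the vertex. In a small ball there, the link consists of two opposite edges of a tetrahedron. The Kauffman relation replaces them by the two other pairs of opposite edges, and both replacements lower $w\cdot n$. ∎

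**Lemma 2.2 (descent).** *Fix $\lambda\in\mathbb R_{\ge0}^E$. Put $\|n\|^2=\sum\lambda_en_e^2$ and $\hat w(n)=(\lambda_en_e)_e/\|n\|$. Let $W$ be a compact set of reducible weights. There are $\rho,\varepsilon>0$ and a finite set $\Delta$ with the following property. If $n\in\mathbb N^E$, $\|n\|\ge\rho$ and $\hat w(n)\in W$, then $F_n$ lies in the sum of those $F_{n+\delta}$ with $\delta\in\Delta$ and $\|n+\delta\|\le\|n\|-\varepsilon$. The same holds over $\mathcal O_\Gamma$.*

*Proof.* Let $w\in W$ have data $N_w,\Delta_w$. Choose $\varepsilon_w>0$ and a neighborhood of $w$ on which $w'\cdot\delta<-2\varepsilon_w$ for $\delta\in\Delta_w$, and $w'_e>\varepsilon_w$ for $e\in\operatorname{supp}w$. Take a finite subcover, and let $\varepsilon$ be the least of its $\varepsilon_w$.

Suppose $\hat w(n)$ lies in the neighborhood of $w$ and $\|n\|$ is large. Then $n_e\ge N_w$ on $\operatorname{supp}w$, and for $\delta\in\Delta_w$,
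$$\|n+\delta\|^2=\|n\|^2+2\|n\|\,\hat w(n)\cdot\delta+\|\delta\|^2\le(\|n\|-\varepsilon)^2.\qquad∎$$

The next lemma adapts an argument of Bullock [Bu].

**Lemma 2.3.** *Let $\Sigma$ be a compact connected oriented surface. Let $P$ be a finite set of framed points in the boundary of $\Sigma\times I$, away from $\Sigma\times\{0\}$. The skein module of tangles with endpoints $P$ is generated by finitely many tangles over $\mathcal S(\Sigma)$, acting along $\Sigma\times\{0\}$.*

*Suppose also that $\Sigma$ is a torus and $\gamma$ is an essential curve with $\gamma\times I$ disjoint from $P$. Then the generators can be chosen so that, for a tangle meeting $\gamma\times I$ in at most $d$ points, the coefficients are combinations of links meeting $\gamma\times I$ in at most $d$ points.*

*Proof.* Tangles in general position miss a vertical arc. We may therefore remove a disc from $\Sigma$, centered on $\gamma$ in the second case. Choose disjoint arcs $a_i$ cutting $\Sigma$ into a disc, with each $a_i\times I$ disjoint from $P$. In the second case, let $a_1$ be what remains of $\gamma$. Drag $P$ into $\partial\Sigma\times\{\frac12\}$ without crossing the $a_i\times I$.

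Resolving crossings and deleting trivial loops increases no intersection count. So it suffices to treat a crossingless diagram $D$ without trivial loops. The arcs $a_i$ cut $D$ into chords.

Suppose $D$ has a closed component, or a component crossing some $a_i$ twice in the same direction. Then some nonempty set of chords, none ending on $P$, has equally many ends on the two sides of each $a_i$. Push these chords towards $\Sigma\times\{0\}$. On each of the two levels, reconnect the ends across each $a_i$ in order.

The result is a product $c\cdot D'$, where $c$ is a link and $D'$ has fewer intersections with the arcs than $D$. The intersection counts of $c$ and $D'$ add up to those of $D$.

The diagram of $c\cdot D'$ differs from $D$ only by a braid across each $a_i$. It therefore equals a signed power times $D$, plus diagrams in which no count is larger and some count is smaller.

By induction, both assertions hold with the following generators: the diagrams without closed components in which each component crosses each $a_i$ at most once in each direction. There are finitely many of these. ∎

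## 3. The relation attached to a normal weight

In this section $\Pi=\Pi_\Gamma$.

**Proposition 3.1.** *Let $w$ be normal. There exist a nonzero $s\in(2\mathbb N)^E$ with $\operatorname{supp}s\subset\operatorname{supp}w$, a signed power $u$, a sign $\kappa$, an integer $N$, and a finite set $\Delta$ with $w\cdot\delta<0$ for all $\delta\in\Delta$, such that the following holds. If $n_e\ge N$ on $\operatorname{supp}w$, then*
$$p_nF_n\subset\sum_{\delta\in\Delta}F_{n+\delta},\qquad\text{where}\qquad p_n=\prod_{\epsilon}\Big(1-uA^{2\kappa\,s\cdot n}\prod_cX_c^{\epsilon_cs_c/2}\Big)\in R[\Gamma].$$
*Here $c$ runs over the two sides of each annulus $\gamma\times[0,1]$ on which $s$ is positive. We write $s_c$ for the value of $s$ on that annulus and $X_c=X_\gamma$. The outer product is over all choices of signs $\epsilon_c$.*

*Proof.* Let $\widehat M$ be $M$ cut along $\Pi$. Let $\Lambda\subset\partial\widehat M$ be the preimage of $\Pi$, with the boundary orientation. Each face of $\Pi$ lifts to two *cells* of $\Lambda$, each triple edge to three *edges*, and each vertex to four vertices.

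Give these strata the weights $w_e$, $\alpha$ and $\tau$ from Section 2. Let $Y\subset\Lambda$ be the union of the strata of positive weight. It is open, because $\tau\le\alpha\le w_e$ for incident strata.

Consider the vectors satisfying the equalities (2.2), with the chosen numberings, for which the quantities $w_e,\alpha,q$ are nonnegative and vanish wherever they vanish for $w$. They form a rational polyhedral cone containing $w$. Choose a nonzero $s$ in this cone with even integer coordinates. Then $\alpha(s),\tau(s),q(s)$ are integers.

**Step 1: a cycle in $Y$.** Shrink each face $e$ slightly away from the triple edges to obtain $e^\circ$. Near a vertex, the shrunken face $ij$ has a corner $p_{ij}$.

This divides $\Lambda$ into the lifts of the $e^\circ$, a thin rectangle along each edge, and a small triangle around each vertex. Let $g$ be the 2-chain with coefficients $s_e/2$, $\alpha(s)$ and $\tau(s)$ on these pieces. It is supported in $Y$. Define the cycle
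$$z=\partial g-\sum_c\tfrac{s_c}{2}\,c,$$
where $c$ now also denotes the corresponding oriented boundary circle of $\Lambda$. The cycle $z$ has two kinds of segments.

*Sides of the $e^\circ$.* The two lifts of a side of the face $ij$ have coefficients $s_{ij}/2-\alpha_i^{jk}(s)$ and $s_{ij}/2-\alpha_j^{ik}(s)$. These are opposite by (2.1). The two cells also induce opposite orientations on the face. So this part of $z$ is the sum of both lifts of a single 1-chain $z_e$ in each face $e$.

*Short sides of the rectangles.* These have coefficient $\alpha(s)-\tau(s)$. The coefficient is $q(s)$ on the four segments crossing the corners (2.3), and zero on the others.

The double transpositions of $\{1,2,3,4\}$ are orientation-preserving symmetries of the vertex model. They permute these four segments transitively, and they preserve the pairs $\{13,24\}$ and $\{14,23\}$. So, after exchanging the labels 3 and 4 if necessary, all four segments run from lifts of $p_{13},p_{24}$ to lifts of $p_{14},p_{23}$.

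**Step 2: realizing the cycle by a braid.** In each $e^\circ$ choose two disjoint small discs, the *core* and the *dock*. Join the dock to each corner of $e^\circ$ by a path missing the core. Let $Y^\circ$ be $Y$ minus the lifted cores.

Place $N$ framed points in the dock of each $e\in\operatorname{supp}w$. Perform the following operations in a fixed order.

- For each directed side in $z_e$, counted with multiplicity, move a point from the dock to its initial corner, along the side, and back to the dock.
- At each vertex, do the following $q(s)$ times. Bring points from the docks to $p_{13}$ and $p_{24}$. *Exchange* them for points at $p_{14}$ and $p_{23}$, and move these to their docks.

During an exchange, let the four lifted points move along the four short segments of Step 1. At all other times the lifts follow the points.

Choose $N\ge3$ so large that no dock runs out. Since $z$ is a cycle, each path from a dock to a corner is traversed equally often in both directions. So each dock ends with $N$ points, which we return to their initial positions and framings.

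This defines a framed braid $\beta$ of the lifted dock points in $Y^\circ$. The total homology class of its strands is $[z]$.

Now let $n_e\ge N$ on $\operatorname{supp}w$. Put the vectors $-e$, for $e\in\operatorname{supp}w$, in $\Delta$. We then need only consider links with exactly $n_e$ points on each such face. Slide the intersection points so that they form a set $P$ consisting of the dock points and of points in the cores.

Let $U$ be the skein module of tangles in $\widehat M$ ending at the preimage $\widetilde P$ of $P$. Let $\pi:U\to F_n$ be the gluing map. Framed braids act on $U$ by being attached in a collar of $\Lambda$.

Moving a point within a face does not change the glued link. An exchange is one term of the Kauffman relation used in Lemma 2.1. Its coefficient is a signed power determined by the local picture, and by (2.2) it preserves $w\cdot n$. The other term replaces the points on $13,24$ by points on $12,34$, which lowers $w\cdot n$ by $2q(w)>0$.

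Add to $\Delta$ the finitely many vectors that arise from these other terms. Writing $F^-=\sum_{\delta\in\Delta}F_{n+\delta}$, we obtain
$$\pi(x)\equiv u_0\,\pi(\beta x)\pmod{F^-}\qquad\text{for all }x\in U,\tag{3.1}$$
where the signed power $u_0$ is independent of $n$ and $P$.

**Step 3: cups are lower terms.** Let $a\subset\Lambda$ be an embedded arc meeting $\widetilde P$ exactly in its endpoints. A tangle has a *cup along $a$* if one of its components, together with $a$, bounds a disc missing the rest of the tangle. Let $U'\subset U$ be spanned by the tangles that have a cup along an arc in $Y$.

Add to $\Delta$ the vectors $-2e$ for $e\in\operatorname{supp}w$. For each corner of positive weight, between faces $e,e'$ and with third face $e''$, also add $e''-e-e'$. All these vectors pair negatively with $w$. We claim that
$$\pi(U')\subset F^-.\tag{3.2}$$

Put $a$ in general position, and induct on the number $k$ of its crossings with edges of $\Lambda$.

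If $k=0$, pushing the cup through its face removes two intersection points. If $k=1$, pushing it through $\Pi$ replaces points on $e$ and $e'$ by one point on $e''$. The corner crossed has positive weight because $a\subset Y$.

If $k\ge2$, then $a$ has a segment crossing a cell $f$ of $Y$ from edge to edge. Since $N\ge3$, the cell contains a marked point $p$ that is not an endpoint of $a$. The two end segments of $a$ do not separate $f$. So we can join $p$ within $f$ to a non-end segment of $a$, by an arc otherwise missing $a$ and $\widetilde P$.

A neighborhood of the resulting tripod is a disc in $Y$ containing three marked points. In a thin collar over this disc, we may take the tangle to be the cup and one vertical strand. The Kauffman relation expresses it through two tangles with cups running along the tripod from $p$ to the two endpoints of $a$. Each of these arcs has fewer than $k$ crossings. This proves (3.2).

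**Step 4: evaluating the braid.** Braids in $Y$ preserve $U'$, since they drag a cup along one arc to a cup along another. On $U/U'$, a full turn of a framing acts by $-A^{\pm3}$. By the Kauffman relation, a half twist along an arc in $Y$, with parallel framings, acts by $A^{\pm1}$. The sign depends only on its handedness.

Let $h$ be the total homology class map from the framed braid group of the lifted dock points in $Y^\circ$ to $H_1(Y^\circ)$. Its kernel is generated by half twists and framing turns. Indeed, each component of $Y^\circ$ contains at least three dock points. For two or more points on a connected surface, the braid group modulo half twists is the fundamental group of the symmetric product, which is $H_1$.

This braid group does not depend on $n$. Hence each element of $\ker h$ acts on $U/U'$ by a signed power independent of $n$ and $P$. We need two further kinds of braids.

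For a cell $f\subset Y$ over the face $e$, let $\ell_f$ move one dock point once counterclockwise around the core. It is a product of $2(n_e-N)$ half twists of one handedness. So it acts on $U/U'$ by $A^{2\kappa(n_e-N)}$. The sign $\kappa$ is the same for all cells, because all carry the boundary orientation.

For a boundary circle $c$ with $s_c>0$, let $x_c$ move one dock point once around a circle parallel to $c$, with no core or other marked point between the two circles. The corresponding curve $\gamma$ can be slid up to this strand so that their diagram has a single crossing. Resolving it gives
$$\gamma=y_c+y_c^{-1}\quad\text{on }U,\tag{3.3}$$
where $y_c$ is $x_c$ times a signed power. The $y_c$ commute, as their supports are disjoint.

Deleting the cores from the chain $g$ shows that
$$h(\beta)=[z]=\sum_f\tfrac{s_f}{2}\,h(\ell_f)-\sum_c\tfrac{s_c}{2}\,h(x_c),$$
where $s_f=s_e$ for a cell $f$ over $e$. Each face has two cells. So $\beta$ acts on $U/U'$ as a fixed signed power times $A^{2\kappa s\cdot n}\prod_cy_c^{-s_c/2}$. Together with (3.1) and (3.2), this gives
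$$\pi\Big(\big(1-uA^{2\kappa s\cdot n}\textstyle\prod_cy_c^{-s_c/2}\big)x\Big)\in F^-\qquad\text{for all }x\in U.$$

Apply this with $x$ multiplied by the analogous factors for all other choices of signs. The full product is invariant under each substitution $y_c\mapsto y_c^{-1}$, so it is a polynomial in the $y_c+y_c^{-1}$. By (3.3), we obtain $p_n\pi(x)\in F^-$. ∎

**Corollary 3.2.** *Every weight on $\Pi_\Gamma$ is reducible over $\mathcal O_\Gamma$. Every weight vanishing on the annuli is reducible over $R$.*

*Proof.* By Lemma 2.1 we may assume that $w$ is normal. Since $s\cdot n\ge\min_{e\in\operatorname{supp}w}n_e$, the exponent of $A$ in $uA^{2\kappa s\cdot n}$ is nonzero once these $n_e$ are large. Then $p_n$ is a unit of $\mathcal O_\Gamma$. If $w$ vanishes on the annuli, then $p_n=1-uA^{2\kappa s\cdot n}$, which is a unit of $R$. ∎

## 4. Proof of Theorems A and B

Apply Lemma 2.2 over $\mathcal O_\Gamma$, with all $\lambda_e=1$ and with $W$ the set of all weights of norm one. By Corollary 3.2 and induction on $\|n\|^2$, the module $\mathcal O_\Gamma\otimes\mathcal S(M)$ is spanned over $\mathcal O_\Gamma$ by the finitely many $F_n$ with $\|n\|<\rho$.

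For a fixed $n$, the intersection points can be slid within their faces into one of finitely many configurations. For each configuration, cut along $\Pi_\Gamma$ and apply Lemma 2.3 to each piece, regarding a ball as a thickened disc. This shows that $F_n$ is finitely generated over $\mathcal S(\partial M\setminus\Gamma)$. Theorem B follows, and with it Theorem A. ∎

## 5. Proof of Theorem C

Let $\Gamma=\{\gamma_1,\dots,\gamma_r\}$. For $d\in\mathbb R^r$, let $\mathcal A_d\subset\mathcal S(\partial M)$ be spanned by the links meeting each $\gamma_j\times I$ in at most $d_j$ points.

### A linear bound

Write vectors for $\Pi_\Gamma$ as $(d,m)$, where $d$ records the annuli.

**Lemma 5.1.** *There are a constant $C$ and a finite set $B$ of links in $M$ such that $F_{(d,m)}\subset\mathcal A_{d+C|m|(1,\dots,1)}B$ for all $(d,m)$.*

*Proof.* Apply Lemma 2.2 over $R$, with $\lambda=0$ on the annuli and $\lambda=1$ elsewhere. This is allowed by Corollary 3.2. After $O(|m|)$ steps we reach vectors $(d',m')$ with $|m'|<\rho$. Each step changes $d$ by a bounded amount.

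The intersections with the faces other than the annuli can now be put in finitely many configurations. Cut along those faces only, and apply the second part of Lemma 2.3 to the thickened tori. ∎

### Contraction

Let $F^T_n$ be the filtration defined by $\Pi_T$. Write $n=(n_\partial,n_{\rm int})$ according to boundary and interior edges of $T$.

Let $\iota_j$ record the geometric intersection numbers of $\gamma_j$ with the three edges of its torus, with all other entries zero. The $\iota_j$ are mutually orthogonal. The hypothesis of Theorem C implies:

$(*)$ *No normal weight $w$ has $w_\partial$ equal to a nonzero linear combination of the $\iota_j$.*

Indeed, the normal weights together with $0$ form a finite union of rational polyhedral cones. A counterexample to $(*)$ could therefore be taken rational. A multiple of it would define a normal surface bounded by copies of the $\gamma_j$.

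We show that $(*)$ implies finite generation over $R[\Gamma]$. Put
$$d(n)=(\iota_j\cdot n)_j,\qquad |d|_*^2=\sum_j\frac{d_j^2}{|\iota_j|^2},\qquad G(t)=\sum_{d\in\mathbb N^r,\ |d|_*\le t}\mathcal A_dB.$$
Then $|d(n)|_*$ is the length of the orthogonal projection of $n_\partial$ onto the span of the $\iota_j$. The boundary parts of normal weights, together with $0$, form a closed cone. By $(*)$ and compactness, there is $c<1$ with
$$|d(w)|_*\le c\,|w_\partial|\qquad\text{for all normal }w.\tag{5.1}$$

A generating link of $F_n^T$ can be isotoped to consist of at most $n_e$ strands along each edge $e$, together with tangles very near the vertices. Put $\Pi_\Gamma$ in general position with respect to the 1-skeleton of $T$, with each $\gamma_j$ meeting the boundary edges minimally.

The link then meets the $j$-th annulus in at most $\iota_j\cdot n+O(|n_{\rm int}|)$ points. It meets the other faces in $O(|n_{\rm int}|)$ points. By Lemma 5.1,
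$$F_n^T\subset G(\psi(n)),\qquad\text{where}\quad \psi(n)=|d(n)|_*+C_1|n_{\rm int}|.\tag{5.2}$$

Choose $\theta\in(c,1)$ and then $D>0$ with $c^2+C_1^2/D<\theta^2$. Use the norm $\|n\|^2=|n_\partial|^2+D|n_{\rm int}|^2$.

If $\hat w(n)$ is normal, then (5.1) and the Cauchy–Schwarz inequality give $\psi(n)<\theta\|n\|$. So the compact set
$$\{\hat w(n):n\in\mathbb R_{\ge0}^E,\ \|n\|=1,\ \psi(n)\ge\theta\}$$
consists of non-normal weights. By Lemmas 2.1 and 2.2, we can lower $\|n\|$ until either it is bounded or $\psi(n)<\theta\|n\|$. With (5.2), this gives
$$F_n^T\subset G(\theta\|n\|+C_2).\tag{5.3}$$

### Finite generation

By Frohman and Gelca [FG], the skein algebra of a torus has a basis consisting of the empty link and elements $(a,b)=(-a,-b)$, indexed by nonzero integer pairs. For coprime $a,b$, the element $(a,b)$ is the simple curve in that class. With the convention $(0,0)=2$,
$$(a,b)(a',b')=A^{ab'-a'b}(a+a',b+b')+A^{a'b-ab'}(a-a',b-b').$$

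Choose coordinates with $\gamma_j=(1,0)$, so that the filtration is by $|b|$. The formula has two consequences.

- Each $\mathcal A_d$ is a finitely generated $R[\Gamma]$-module.
- On one torus, if $b\ge1$ and the edge $e$ meets $\gamma_j$ in $b'\ge1$ points, then $\mathcal A_{b+b'}\subset\mathcal A_b\,e+\mathcal A_{b+b'-1}$.

Given $d\in\mathbb N^r$, put
$$k_j=\max\big(0,\lfloor(d_j-1)/|\iota_j|^2\rfloor\big),\qquad n=\sum_jk_j\iota_j,\qquad d'=d-d(n).$$
Then $\|n\|\le|d|_*$, the vector $d'$ is bounded, and $d'_j\ge1$ whenever $k_j>0$. Let $y$ be a product of the boundary edges, with $e$ occurring $n_e$ times. Iterating the second consequence gives
$$\mathcal A_d\subset\mathcal A_{d'}\,y+\sum_j\mathcal A_{d-\mathbf e_j},$$
where $\mathbf e_j$ is the $j$-th basis vector of $\mathbb Z^r$.

Also $yB\subset F^T_{n+n^0}$ for a fixed $n^0$. So (5.3) yields
$$\mathcal A_dB\subset G(\theta|d|_*+C_3)+\sum_j\mathcal A_{d-\mathbf e_j}B.$$
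If $|d|_*>t_0:=C_3/(1-\theta)$, the right side involves only vectors of norm smaller than $|d|_*$. By induction, $\mathcal S(M)=G(t_0)$. This is finitely generated over $R[\Gamma]$ by the first consequence.

### Some $\Gamma$ satisfies $(*)$

This is a version of the isotropy argument of Hatcher [Ha] and Jaco–Sedgwick [JS].

Given weights $w,w'$ and an oriented triangle with edges $a,b,c$ in cyclic order, form the determinant with rows $(1,1,1)$, $(w_a,w_b,w_c)$ and $(w'_a,w'_b,w'_c)$. Its sum over the four faces of a tetrahedron is the same determinant, formed from the three sums over opposite edges. This vanishes if $w$ and $w'$ satisfy the same equality (2.2).

Now sum over all tetrahedra. The interior triangles cancel, and the two triangles of each boundary torus contribute equally. So the boundary parts of normal weights lie in finitely many Lagrangian subspaces of $\bigoplus_jV_j$, where $V_j=\mathbb R^3/\mathbb R(1,1,1)$ carries its area form.

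Every Lagrangian subspace is transverse to a coordinate Lagrangian [Arn, §41]. So the tuples of lines $\ell_j\subset V_j$ whose sum is transverse to all these subspaces form a nonempty Zariski open subset of $(\mathbb{RP}^1)^r$.

The slopes with intersection vectors $(1,k,k+1)$ determine infinitely many lines in each $V_j$. A product of infinite sets is Zariski dense, so some $\Gamma$ satisfies $(*)$. ∎

## 6. Proof of Theorem D

Let $M$ be the knot exterior and let $\Bbbk=\mathbb Q(A)$. Define operators on sequences $\mathbb Z\to\Bbbk$ by $(Lf)(n)=f(n+1)$ and $(Qf)(n)=A^{2n}f(n)$.

We use the following standard fact ([FG]; [Lê, §1]). Evaluating a skein in $S^3$ together with the colored knot defines a linear map $x\mapsto\langle x\rangle$ from $\mathcal N=\Bbbk\otimes\mathcal S(M)$ to sequences, with $\langle\emptyset\rangle=J$. Under this map, the boundary curve of slope $a/b$ acts as $\pm(X+X^{-1})$, where $X=A^{ab}Q^aL^b$.

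By taking mirror images, it suffices to treat lowest exponents. Fix a progression $n=n_0+rm$ on which $\nu(n)$ is eventually a polynomial $-\frac abn^2+O(n)$, with $a,b$ coprime and $b>0$. Refining it, assume $b\mid r$.

Let $\gamma$ have slope $a/b$, and let $X$ be as above. Choose $a',b'$ with $ab'-a'b=1$, and put $Z=A^{a'b'}Q^{a'}L^{b'}$.

Call a nonzero Laurent polynomial over $\Bbbk$ *special* if each of its nonzero roots has a positive power lying in $A^{\mathbb Z}$. We run one argument in two settings.

- For part 2, let $\Omega$ be the set of special polynomials.
- For part 1, suppose that $\gamma$ is not the boundary slope of a normal surface, and let $\Omega$ be the set of nonzero monomials.

### A recurrence

By Theorem B or Theorem C respectively, there is a finitely generated $\Bbbk[\gamma]$-submodule $\mathcal N_1\subset\mathcal N$ with the following property. Each element of $\mathcal N/\mathcal N_1$ is killed by a polynomial in $\gamma$ that, written in terms of $X$, lies in $\Omega$. In the first setting, one obtains it by multiplying a product of binomials by its image under $X\mapsto X^{-1}$, and using that $\Bbbk[X^{\pm1}]$ is free over $\Bbbk[\gamma]$.

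Let $t$ run over $1,X,Z,ZX$. Every $X^iZ^j$ is a sum of terms $t\,p(X+X^{-1})\,p'(Z+Z^{-1})$, with $p,p'$ polynomials. So $X^iZ^jJ\in\sum_tt\langle\mathcal N\rangle$.

Conjugation by $t$ multiplies $X$ by a power of $A$, and so preserves $\Omega$. Hence each $Z^jJ$ has an $\Omega$-multiple in the finitely generated $\Bbbk[X^{\pm1}]$-module $\sum_t\Bbbk[X^{\pm1}]\,t\langle\mathcal N_1\rangle$.

This module is also finitely generated over $\Bbbk[X^{\pm r}]$, and every element of $\Omega$ divides some $p(X^r)$ with $p\in\Omega$. Invert these $p(X^r)$ and apply the ascending chain condition to $J,Z^rJ,Z^{2r}J,\dots$. After clearing denominators and multiplying by a power of $Z^{-r}$, we obtain
$$\chi_0(X^r)J=\sum_{i=1}^dZ^{-ri}c_i(X^r)J,\tag{6.1}$$
where $\chi_0\in\Omega$ and the $c_i$ are Laurent polynomials.

Put $f(m)=A^{-\nu(n)}J(n)$, which has $A$-adic order zero. Let $\Theta$ be the shift $m\mapsto m+1$. For $r\mid j$ and large $n$ in the progression,
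$$A^{-\nu}Q^iL^jA^{\nu}=A^{2(i-ja/b)n+\mathrm{const}}\,\Theta^{j/r}.$$
So $X^r$ becomes a constant times $\Theta^b$, and $Z^{-r}$ becomes a constant times $A^{(2r^2/b)m}\Theta^{-b'}$. For large $m$, equation (6.1) becomes
$$\chi(\Theta)f=\sum_{i\ge1}A^{im}p_i(\Theta)f,\tag{6.2}$$
where the sum is finite, $\chi\in\Omega$, and $p_i\in\Bbbk[\Theta^{\pm1}]$.

### Part 1

Here $\chi$ is a monomial. So the left side of (6.2) has constant order, while the order of the right side tends to infinity. This contradiction proves part 1.

### Part 2

Choose $h$ such that every nonzero root of $\chi$ has the form $\xi=\zeta A^\rho$, with $\zeta^h=1$ and $\rho\in\frac1h\mathbb Z$. Put $\mathbb F=\mathbb C(\!(A^{1/h})\!)$.

Let $\mathcal E$ be the $\mathbb F$-span of the sequences $m^i\xi^m$, over all $\xi$ of this form. Put $\mathcal E_k=\mathcal E+O(A^{km})$. These spaces are stable under $\Theta^{\pm1}$, and $A^m\mathcal E_k\subset\mathcal E_{k+1}$.

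We claim that $(\Theta-\xi)g\in\mathcal E_k$ implies $g\in\mathcal E_k$. Since $\Theta-\xi$ maps $\mathcal E$ onto itself, we may assume that $(\Theta-\xi)g=O(A^{km})$. Then the successive differences of $\xi^{-m}g(m)$ are $O(A^{(k-\rho)m})$.

- If $\rho<k$, this sequence converges to some $c\in\mathbb F$, and $g=c\,\xi^m+O(A^{km})$.
- If $\rho\ge k$, summing the differences gives $g=O(A^{km})$.

This proves the claim.

Now $f\in\mathcal E_0$. If $f\in\mathcal E_k$, then (6.2) gives $\chi(\Theta)f\in\mathcal E_{k+1}$. Applying the claim to each linear factor of $\chi$ gives $f\in\mathcal E_{k+1}$. So $f\in\mathcal E_k$ for all $k$.

On a progression $m=m_0+hl$, this gives expansions $\sum_j\Phi_j(l)A^{jl}$ of $f$ to every order, with $\Phi_j\in\mathbb F[l]$. A nonzero element of $\mathbb F[l]$ has constant order for large $l$. So the $\Phi_j$ are unique. Since $f$ has order zero, they vanish for $j<0$, and $\Phi_0\ne0$.

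For large $l$, each fixed coefficient of $\Phi_j(l)$ equals the corresponding coefficient of $A^{-jl}\big(f-\sum_{i<j}\Phi_i(l)A^{il}\big)$. By induction on $j$, it follows that $\Phi_j\in\mathbb Q(\!(A)\!)[l]$. Passing to a common multiple of the finitely many moduli completes the proof. ∎
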